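# Systems of cubic forms over non-dyadic local fields in almost linearly many variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $r$ cubic forms over a $p$-adic field, $p$ odd, have a common non-trivial zero once the number of variables exceeds $Cr(\log 2r)^4$, with $C$ an absolute constant. The best earlier bound is quadratic in $r$, and $9r$ variables never suffice for all systems. The proof rests on a count of the forms of small rank in a stable space of cubic forms over a finite field, and on integral models that carry auxiliary quadratic equations.

## Introduction

For a finite extension $K$ of $\mathbb Q_p$, let $V_K(r)$ be the largest number of variables in which some system of $r$ cubic forms over $K$ has only the trivial zero. A single form is well understood: $V_K(1)=9$ by Dem'yanov [De] and Lewis [Le]. Copies of an extremal form in disjoint variables give $V_K(r)\ge 9r$. Artin's conjecture predicts equality, and Ax and Kochen [AK] proved this for $K=\mathbb Q_p$ when $p$ is large in terms of $r$.

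When the field is fixed and $r$ grows, even the exponent of growth has been unknown. Over $\mathbb Q_p$, Schmidt [Sc] obtained the bound $5300r(3r+1)^2$. Dietmann [Di] recently found a bound of order $r^2$ for $p\ge5$. The best result so far is that of Dietmann and Wooley [DW, Thm. 1.2], who obtain $26r^2$ for odd $p$ and $30r^2$ for $p=2$.

We determine the exponent for all odd $p$. Theorem 6.1 gives an absolute constant $C$ such that
$$9r\le V_K(r)\le Cr(\log 2r)^4$$
for all $r$ and all $K$ of odd residue characteristic. We do not treat $p=2$, and we do not remove the logarithms. Our constant is large, so the bound of [DW] remains better for small $r$.

Part 1 concerns finite fields and may be of independent interest. Call a space of forms stable if no subspace of it lies in an ideal with few generators of lower degree, "few" being measured against the dimension of the subspace. Theorems 3.1 and 4.1 show that such a space contains very few forms of small rank, however small the field. Part 2 deduces that stable systems have non-singular zeros (Theorem 5.1) and applies this to the $p$-adic problem.

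We now describe the method and its antecedents. Minimization of integral models goes back to Birch, Lewis and Murphy [BLM]; see also [Sc], [HB]. For cubic systems in $n$ variables it makes every form in the reduced pencil have $h$-invariant at least $n/(3r)$ [DW, Lemma 4.1]. To add up the exponential sums over the whole pencil, one needs this to exceed a multiple of $r$, which leads to a quadratic bound. We allow forms of much smaller rank and count them. Heath-Brown [HB] did this for quadratic forms over residue fields of size at least $(2r)^r$, using algebraic geometry.

Two difficulties arise. First, many cubics may lie in the ideal of a few quadrics of large rank, as $x_1g,\dots,x_jg$ do, and linear substitutions cannot exploit this. We therefore adjoin equations $g=\pi u$, with $\pi$ a uniformizer and $u$ a new variable of degree two. This combines Néron's dilatations [BLR] with the replacement of forms by their factors, as in [AH].

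Second, degree bounds give no useful count over a small field. Instead we use that a random walk on a finite abelian group returns to the origin with probability at least the reciprocal of its order. We show that a return forces many of the steps to lose rank modulo an ideal determined by the earlier steps. That ideal is found by convex optimization over filtrations, in the spirit of Kempf [Ke] and Derksen [Der]. The estimate controlling it (Lemma 2.2) adapts the analysis of "follow the regularized leader" in online learning [SS]. An analogue of our counts for the Hamming weight is in [KPS]. The only substantial result we quote is the comparison of slice rank and analytic rank by Cohen and Moshkovitz [CM].

**Contents.** Part 1: 1. Stable spaces of forms. 2. Weightings and balanced sequences. 3. Quadrics of small rank. 4. Cubics of small rank. Part 2: 5. Non-singular zeros over the residue field. 6. Models with auxiliary quadrics.

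# Part 1. Forms of small rank over finite fields

## 1. Stable spaces of forms

This section fixes the terminology and collects the algebraic facts needed later. Throughout the paper, $k$ is a finite field of odd order $q$, and logarithms are to base $2$ unless a base is shown.

**1.1. Forms.** Let $n\ge2$. Let $S$ be a graded polynomial ring over $k$ in at most $n$ variables $x_i$ of degree $1$ and finitely many variables $u_j$ of degree $2$. Elements of $S_1,S_2,S_3$ are called *linear forms*, *quadrics* and *cubics*. They are *pure* if no $u_j$ occurs. We write $(E)$ for the ideal generated by $E$. For a subspace $L\subseteq S_1$, the quotient $S/(L)$ is again a ring of this kind, and $L^\perp\subseteq S_1^*$ denotes the annihilator of $L$.

The *support* of a pure quadric $g$ is the least $L$ with $g\in\operatorname{Sym}^2L$; its dimension is the rank of $g$. For a subspace $Q\subseteq S_2$ and a cubic $f$, put
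$$h_Q(f):=\min\{\dim L\mid L\subseteq S_1,\ f\in(Q,L)\}.$$
Thus $h_0$ is the usual $h$-invariant. Finally, let $Z:=\{\ell^3\mid\ell\in S_1\}$ in characteristic $3$ and $Z:=0$ otherwise. In both cases $Z$ is a subspace of $S_3$.

**1.2. Stability.** Let $c\ge1$. A subspace $Q\subseteq S_2$ is *$c$-stable* if
$$\dim\big(Q\cap(L)\big)\le(\dim L)/c\qquad\text{for all subspaces }L\subseteq S_1.$$
A subspace $W\subseteq S_3$ is *$c$-stable over $Q$* if
$$\dim\big(W\cap(Q,E)\big)\le(\dim E)/c\qquad\text{for all graded subspaces }E\subseteq S_1\oplus S_2.$$
In the second case $\dim W\le n$, and $h_Q(f)\ge c$ for $0\ne f\in W$. Likewise, a $c$-stable space of pure quadrics has dimension at most $n$, and its non-zero members have rank at least $c$.

**1.3. Lemma.** *Let $L\subseteq S_1$. A tensor in $L\otimes S_2$ whose product in $S_3$ is zero lies in $L\otimes(L)_2$.*

*Proof.* Write the tensor as $\sum\ell_j\otimes g_j$ with $(\ell_j)$ a basis of $L$. Reducing $\sum\ell_jg_j=0$ modulo all basis vectors other than $\ell_j$ gives $g_j\in(L)$. $\square$

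**1.4. Lemma.** *Let $Q$ be $c$-stable with $c\ge2$, and let $L,N\subseteq S_1$. If a cubic $g$ lies in both $(L)^2$ and $(Q,N)$, then $g\in(E)$ for some $E\subseteq S_1$ with*
$$\dim E\le4\dim N+2(\dim L)/c.$$

*Proof.* Write $g=\sum_{b=1}^{\kappa}\lambda_bs_b+\sum_j\mu_jg_j$, where the $\lambda_b\in S_1$ are independent, the $s_b\in Q$ are independent, and $(\mu_j)$ is a basis of $N$. Put $E:=N+\sum k\lambda_b$ and $L':=L+E$. Since $g\in L\cdot(L)_2$, Lemma 1.3 gives
$$\sum\lambda_b\otimes\bar s_b=-\sum\mu_j\otimes\bar g_j\qquad\text{in }L'\otimes\big(S_2/(L')_2\big).$$
So the $\bar s_b$ span a space of dimension at most $\dim N$. Hence
$$\kappa-\dim N\le\dim\big(Q\cap(L')\big)\le(\dim L+\dim N+\kappa)/c,$$
and $\kappa\le3\dim N+2(\dim L)/c$. $\square$

The next lemma is a variant of Flanders's theorem [Fl].

**1.5. Lemma.** *Let $\mathcal M$ be a space of quadratic forms on a finite-dimensional $k$-space, and let $\rho$ be the largest rank in $\mathcal M\otimes\bar k$. Then $\mathcal M$ vanishes on a $k$-subspace of codimension at most $\rho$.*

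*Proof.* Take $0\ne g\in\mathcal M$, of rank $s$ and with radical $X$. If $g'\in\mathcal M\otimes\bar k$ has rank $s'$ on $X$, then $tg+g'$ has rank at least $s+s'$ for general $t\in\bar k$. Hence $s'\le\rho-s$, and induction applies to the restriction of $\mathcal M$ to $X$. $\square$

**1.6. Analytic rank.** The *analytic rank* $\operatorname{ark}T$ of a trilinear form $T$ over $k$ is $-\log_q$ of the proportion of pairs $(a,b)$ with $T(a,b,\cdot)=0$. It is additive on direct sums. The *slice rank* $\operatorname{srk}T$ is the least number of terms needed to write $T$ as a sum of products of a linear form in one argument and a bilinear form in the other two. Since $k\neq\mathbb F_2$,
$$\operatorname{ark}T\le\operatorname{srk}T\le9\operatorname{ark}T.$$
The first inequality is in [Lo]. The second is [CM, Thm. 1], where the constant is $8.13$.

For a pure cubic $f$, let $T_f(a,b,c)$ be the coefficient of $t_1t_2t_3$ in $f(t_1a+t_2b+t_3c)$, and put $\operatorname{ark}f:=\operatorname{ark}T_f$. We have $T_f=0$ if and only if $f\in Z$. This gives:

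(a) $f\in Z+(L)$ for some $L\subseteq S_1$ with $\dim L\le9\operatorname{ark}f$.

(b) If $f\in(L)$ with $L\subseteq S_1$, then $\operatorname{ark}f\le3\dim L$.

## 2. Weightings and balanced sequences

The three lemmas of this section are the combinatorial tools for our counts. They do not involve forms.

**2.1. Weightings.** A *weighting* $a$ of a finite-dimensional $k$-space $X$ assigns weights $a_j\in[0,1]$ to the vectors of some basis. Let $X^{a\ge s}$ be the span of the basis vectors of weight at least $s$. We identify weightings that define the same filtration, and put $|a|:=\sum a_j$ and $\|a\|^2:=\sum a_j^2$.

Any two filtrations of $X$ have a common adapted basis. In such a basis we may form $(a+a')/2$ and $\|a-a'\|^2$. A real function $\Psi$ on weightings is *convex* if it is lower semicontinuous in the weights for each basis, and
$$\Psi\big((a+a')/2\big)\le\big(\Psi(a)+\Psi(a')\big)/2$$
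in every common adapted basis. As $k$ is finite, a lower semicontinuous function attains its minimum.

**2.2. Lemma.** *Let $\Psi_0\le\Psi_1\le\dots\le\Psi_M$ be convex functions on the weightings of $X$, with $\Psi_0(a)\ge-|a|/2$. Let $a^{(i)}$ minimize*
$$\Phi_i(a):=\|a\|^2+|a|+\Psi_i(a).$$

(a) *$|a^{(i)}|\le2\Psi_i(0)$.*

(b) *Suppose $\Phi_M$ takes a value at most $tM$. Then for at least $M/2$ indices $i\ge1$ we have $(\Psi_i-\Psi_{i-1})(a^{(i)})\le2t$ and*
$$X^{a^{(i)}\ge1/4}\subseteq X^{a^{(i-1)}\ge1/8}+L^+$$
*for a subspace $L^+$, depending on $i$, of dimension at most $256t$.*

*Proof.* We have $\Phi_i(a)\ge|a|/2\geq 0$, and comparison with $a=0$ gives (a).

Comparing $a^{(i-1)}$ with the midpoint of $a^{(i-1)}$ and $a^{(i)}$ gives
$$\Phi_{i-1}(a^{(i)})\ge\Phi_{i-1}(a^{(i-1)})+\tfrac12\|a^{(i)}-a^{(i-1)}\|^2.$$
Summing over $i$, we obtain
$$\sum_{i=1}^M\Big(\tfrac12\|a^{(i)}-a^{(i-1)}\|^2+(\Psi_i-\Psi_{i-1})(a^{(i)})\Big)\le\Phi_M(a^{(M)})\le tM.$$
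At least half of the summands are at most $2t$. For such an index, let $L^+$ be spanned by the vectors of the common basis whose two weights differ by more than $1/8$. There are at most $64\cdot4t$ of them. $\square$

**2.3. Lemma.** *Let $W$ be a finite abelian group, $\mathcal W\subseteq W$ non-empty, $M>0$ even and $\theta>0$. Suppose a set $\mathcal B(\sigma)\subseteq\mathcal W$ is attached to every sequence $\sigma$ of fewer than $M$ elements of $\mathcal W$. Call $(f_1,\dots,f_M)\in\mathcal W^M$* balanced *if $\sum(-1)^if_i=0$, and call $i$ a* hit *if $f_i\in\mathcal B(f_1,\dots,f_{i-1})$. If every balanced sequence has at least $\theta M$ hits, then for some $\sigma$,*
$$|\mathcal B(\sigma)|\ge\big(2|W|^{1/M}\big)^{-1/\theta}\,|\mathcal W|.$$

*Proof.* Choose the $f_i$ uniformly and independently. The sums over even and over odd indices are independent and identically distributed, so they agree with probability at least $1/|W|$. Let $\beta$ be the largest of the ratios $|\mathcal B(\sigma)|/|\mathcal W|$. Given $j$ indices are all hits with probability at most $\beta^j$. Hence $1/|W|\le2^M\beta^{\theta M}$. $\square$

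**2.4. Lemma.** *Let $W$ be a $k$-space of dimension at most $n$, $\mathcal W\subseteq W$, $t\ge1$, and $B\geq 2$ an even integer. Suppose that for every subspace $W'$, every non-empty $\mathcal W'\subseteq\mathcal W\cap W'$ and every even $M\ge B$, there is a subspace $W''\subseteq W'$ with*
$$\dim W''\le BMt,\qquad|\mathcal W'\cap W''|\ge\big(2|W'|^{1/M}\big)^{-B\log n}|\mathcal W'|.$$
*Then $|\mathcal W|\le q^{7B^2t\log^2n}$.*

*Proof.* Start with $W'=W$ and $\mathcal W'=\mathcal W$. As long as $w:=\dim W'\ge2B^2t$, apply the hypothesis with the largest even $M\le w/(2Bt)$. Then $M\geq B$ and $M\ge w/(4Bt)$, so $2|W'|^{1/M}\le q^{5Bt}$. Each step at least halves the dimension and keeps a proportion at least $q^{-5B^2t\log n}$ of the set. After at most $\log n$ steps, the remaining set has at most $q^{2B^2t}$ elements. $\square$

## 3. Quadrics of small rank

The quadratic case is needed in Section 5. It also shows the counting argument in its simplest form.

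**3.1. Theorem.** *There is an absolute constant $A$ with the following property. If $Q$ is a $c$-stable space of pure quadrics with $c\ge A\log^2n$, then for every $R\ge0$ at most $q^{R/1000}$ elements of $Q$ have rank at most $R$.*

*Proof.* By 1.2 we may assume $c\le R\le n$. Let $W'\subseteq Q$ be a subspace and $M>0$ an even integer. Suppose the elements of a non-empty set $\mathcal W'\subseteq W'$ have rank at most $R'$ modulo $(L)$, where $L\subseteq S_1$. We work in $S/(L)$.

Let $(g_1,\dots,g_M)$ be a balanced sequence in $\mathcal W'$, with supports $L_i$. The orthogonal sum of the $(-1)^ig_i$ is non-degenerate on $\bigoplus L_i^*$. It vanishes on the image of $S_1^*$, which has the same dimension as $\sum L_i$. Hence $\dim\sum L_i\le MR'/2$. So for at least $M/3$ indices $i$, the image of $L_i$ modulo $L_1+\dots+L_{i-1}$ has dimension at most $3R'/4$.

Apply Lemma 2.3, with $\mathcal B(g_1,\dots,g_{i-1})$ the set of elements of rank at most $3R'/4$ modulo $(L_1,\dots,L_{i-1})$. After adding at most $MR'$ linear forms to $L$, a proportion at least $(2|W'|^{1/M})^{-3}$ of $\mathcal W'$ has rank at most $3R'/4$ modulo $(L)$.

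Start with $L=0$ and $R'=R$, and repeat until $R'<1$. This takes $O(\log n)$ steps and ends with $\dim L\le4MR$. The surviving elements lie in $W'':=W'\cap(L)$, whose dimension is at most $4MR/c$. Thus Lemma 2.4 applies to the set of quadrics of rank at most $R$, with $t=R/c$ and an absolute $B$. Take $A\ge7000B^2$. $\square$

## 4. Cubics of small rank

This section proves the corresponding count for cubics, modulo a space of quadrics whose dimension may be far larger than the ranks in question.

**4.1. Theorem.** *There is an absolute constant $A$ with the following property. Let $Q\subseteq S_2$ be $A$-stable, and let $W\subseteq S_3$ be $c$-stable over $Q$ with $c\ge A\log^2n$. Then for every $R\ge0$,*
$$\#\{f\in W\mid h_Q(f)\le R\}\le q^{R/1000}.$$

We use a parameter $0<\eta\le1/2$, which will be fixed in 4.11 as an absolute constant. Put $c_0:=4/\eta$ and assume that $Q$ is $2c_0$-stable.

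**4.2. Envelopes.** An *envelope* is an ideal $J\supseteq(Q)$ generated by linear forms and quadrics. Let $J_1,J_2$ be its components of degree $1$ and $2$, and let $Q_J$ be the image of $J_2$ in $S/(J_1)$. Put
$$\operatorname{cost}J:=\dim J_1+c_0(\dim Q_J-\dim Q).$$
We call $J$ *reduced* if $Q_J$ is $c_0$-stable in $S/(J_1)$. The ideal $(Q)$ is a reduced envelope of cost $0$. Adjoining one generator raises the cost by at most $c_0$.

**4.3. Lemma.** (a) *Every envelope is contained in a reduced envelope of no greater cost.*

(b) *Every envelope has the form $J=(Q,E)$ with $E\subseteq S_1\oplus S_2$ graded and $\dim E\le2\operatorname{cost}J$.*

*Proof.* (a) Adjoining a space of linear forms that violates stability lowers the cost and enlarges $J_1$.

(b) Let $e_2$ be the codimension in $Q_J$ of the image of $Q$. We can take $\dim E=\dim J_1+e_2$, and
$$\operatorname{cost}J=\dim J_1+c_0e_2-c_0\dim\big(Q\cap(J_1)\big)\ge\tfrac12\dim J_1+c_0e_2.\qquad\square$$

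**4.4. Types.** For $e\in\{1,2,3\}$, a cubic $f$ has *type $(e;\alpha,\tau)$ modulo $J$* if
$$f\in J+Z+(N)+(L)^e$$
for some $N,L\subseteq S_1$ with $\dim N\le\alpha$ and $\dim L\le\tau$. This property persists when $J$ is enlarged. The next proposition either lowers $\tau$ or moves to the next value of $e$.

**4.5. Proposition.** *There are constants $B_1=1,B_2,B_3,B_4\geq 1$, independent of $\eta$, with the following property. Let $J$ be a reduced envelope, $R\ge1$, and $M\ge1/\eta$ even. Let $\mathcal W$ be a non-empty subset of a subspace $W'\subseteq S_3$. Suppose all its elements have type $(e;\alpha,\tau)$ modulo $J$, where*
$$\alpha\le B_e\eta R,\qquad\tau\le B_eR,\qquad\alpha=0\ \text{ if }e=1.$$
*Then there are a reduced envelope $J'\supseteq J$ and a subset $\mathcal W'\subseteq\mathcal W$ with*
$$\operatorname{cost}J'\le\operatorname{cost}J+O_\eta(MR),\qquad|\mathcal W'|\ge\tfrac12\big(2|W'|^{1/M}\big)^{-1/\eta}|\mathcal W|,$$
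*such that one of the following holds modulo $J'$.*

(i) *All elements of $\mathcal W'$ have type $(e;\alpha,\tau-\eta R)$.*

(ii) *All elements of $\mathcal W'$ have type $(e+1;B_{e+1}\eta R,B_{e+1}R)$ if $e\le2$, and type $(1;0,B_4\eta R)$ if $e=3$.*

The proof occupies 4.6–4.10.

**4.6. The common set-up.** We work in $S/(J_1)$, so that $J=(Q_J)$. For each $f\in\mathcal W$, fix spaces $N_f,L_f$ as in 4.4. Given a sequence $f_1,f_2,\dots$, we write $N_i,L_i$ for $N_{f_i},L_{f_i}$, and similarly for other data.

To every sequence $\sigma=(f_1,\dots,f_{i-1})$ with $i\le M$ we shall attach an envelope $J(\sigma)$. It is generated by $J$, by $L_1,\dots,L_{i-1}$, and by $O_\eta(MR)$ further forms depending only on $\sigma$. Let $\mathcal B(\sigma)$ consist of the $f\in\mathcal W$ that have the type in (i) or the type in (ii) modulo $J(\sigma)$. By Lemmas 2.3 and 4.3(a), it suffices to show that every balanced sequence has at least $\eta M$ hits.

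Put $d_i:=\dim\big(L_i\cap(L_1+\dots+L_{i-1})\big)$. If $d_i\ge\eta R$, then $i$ is a hit, by alternative (i). So we need only consider balanced sequences with fewer than $\eta M$ such indices. For these, with $L:=\sum L_i$,
$$D:=\sum d_i=\sum\dim L_i-\dim L\le(B_e+1)\eta MR.\tag{1}$$
We shall find $M/2$ hits by alternative (ii). Note that $\eta MR\ge1$.

**4.7. The case $e=1$.** For each $f\in\mathcal W$, fix a linear map $\varphi_f\colon L_f^*\to S_2$ with
$$f\equiv\sum_j\ell_j\,\varphi_f(\ell_j^*)\pmod{J+Z},\tag{2}$$
where $(\ell_j)$ and $(\ell_j^*)$ are dual bases. The right side does not depend on their choice. Given a sequence, put $X_i:=Q_J\oplus L_1^*\oplus\dots\oplus L_i^*$. Let $\varphi\colon X_i\to S_2$ be the sum of the inclusion of $Q_J$ and the maps $\varphi_{f_1},\dots,\varphi_{f_i}$.

A weighting $a$ of $S_1$ gives weights to the monomials of $S_2$ in an adapted basis: weights add under multiplication, and each $u_j$ has weight $0$. Let $S_2^{a\ge s}$ be the span of the monomials of weight at least $s$. Put
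$$X_i^{a\ge s}:=\varphi^{-1}(S_2^{a\ge s}),\qquad\delta_i(a):=\int_0^1\dim X_i^{a\ge s}\,ds.$$

For $\xi\in X_i$, let $v_a(\xi)$ be the minimum of $1$ and the weights of the monomials occurring in $\varphi(\xi)$. For a fixed basis of $S_1$, this is continuous and concave in the weights. Now $\delta_i(a)$ is the maximum of $\sum v_a(\xi)$ over all bases of $X_i$, and every basis adapted to the filtration attains it. Using a basis of $X_i$ adapted to two such filtrations, we see that
$$\Psi_i:=\eta^{-1}(\dim X_i-\dim Q_J-\delta_i)$$
is convex.

For $s>0$, the space $S_2^{a\ge s}$ lies in the ideal generated by $S_1^{a\ge s/2}$. Stability of $Q_J$ therefore gives $\delta_0(a)\le2|a|/c_0$, that is, $\Psi_0(a)\ge-|a|/2$. Moreover,
$$(\Psi_i-\Psi_{i-1})(a)=\eta^{-1}\int_0^1\operatorname{codim}\big(\text{image of }X_i^{a\ge s}\text{ in }L_i^*\big)\,ds\ge0,\tag{3}$$
and $\Psi_i(0)\le MR/\eta$.

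Choose minimizers $a^{(i)}$ as in Lemma 2.2, each depending only on $f_1,\dots,f_i$. As further generators of $J(f_1,\dots,f_{i-1})$ we take $\varphi(L_1^*),\dots,\varphi(L_{i-1}^*)$ and $S_1^{a^{(i-1)}\ge1/8}$. By Lemma 2.2(a), these have total dimension $O_\eta(MR)$.

Now let the sequence be balanced and satisfy (1). By (2),
$$\sum_i(-1)^i\sum_j\ell_{ij}\,\varphi(\ell_{ij}^*)+\ell_0\cdot\ell_0^2\in S_1\cdot Q_J$$
for some linear form $\ell_0$, which is zero unless the characteristic is $3$. Put $L':=L+k\ell_0$, so $\dim L'\le2MR$. Write the displayed element as $\sum_{b=1}^\kappa\lambda_bs_b$ plus an element of $L'\cdot Q_J$, with the $\lambda_b$ independent modulo $L'$ and the $s_b\in Q_J$ independent. Put $L'':=L'+\sum k\lambda_b$.

The resulting relation is a tensor in $L''\otimes S_2$ with product zero. By Lemma 1.3, its contraction with any $y\in(L'')^*$ lies in $(L'')$. Taking $y$ zero on $L'$ shows that all $s_b\in(L'')$. Hence $c_0\kappa\le\dim L'+\kappa$, and $\dim L''\le4MR$.

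An arbitrary $y$ yields an element $\xi\in X_M$ with $\varphi(\xi)\in(L'')$ whose $L_i^*$-component is $(-1)^iy|_{L_i}$ for every $i$. These elements span a space of dimension at least $\dim L$. Let $a$ be $1$ on $L''$ and $0$ on a complement. Then $\delta_M(a)\ge\dim L$, so by (1),
$$\Phi_M(a)\le8MR+D/\eta\le10MR.$$

Apply Lemma 2.2(b) with $t=10R$, and let $i$ be one of the indices it provides. The integrand in (3) is non-decreasing. So the image of $X_i^{a^{(i)}\ge1/2}$ in $L_i^*$ is the annihilator of a space $N'\subseteq L_i$ of dimension at most $40\eta R$. Use (2) with a basis of $L_i$ extending a basis of $N'$. For each basis vector $\ell_j$ outside $N'$,
$$\varphi(\ell_j^*)\in\varphi(X_{i-1})+S_2^{a^{(i)}\ge1/2}\subseteq J(f_1,\dots,f_{i-1})+(L^+),$$
where $\dim L^+\le2560R$. Therefore
$$f_i\in J(f_1,\dots,f_{i-1})+Z+(N')+(L_i+L^+)^2,$$
and $i$ is a hit if we take $B_2:=2561$.

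**4.8. Preparation for $e=2,3$.** For each $f\in\mathcal W$, fix a cubic $g_f\in(L_f)^e$ with $f-g_f\in J+Z+(N_f)$. It is pure. For a balanced sequence, $g:=\sum(-1)^ig_i$ lies in $(L)^2$. It also lies in $(Q_J,N)$, where $N$ is spanned by the $N_i$ and at most one more linear form, so that $\dim N\le(B_e+1)\eta MR$. Lemma 1.4 gives $E\subseteq S_1$ with
$$g\in(E),\qquad\dim E\le(5B_e+4)\eta MR.$$
Let $Y$ be the image of $E^\perp$ in $\bigoplus L_i^*$. If (1) holds, its codimension $D'$ satisfies
$$D'\le D+\dim E\le(6B_e+5)\eta MR.\tag{4}$$

**4.9. The case $e=2$.** Fix $m_f\in\operatorname{Sym}^2L_f\otimes S_1$ with product $g_f$. For a weighting $a$ of $S_1$, put $\psi_f(a):=\eta^{-1}\min|b|$. The minimum is over the weightings $b$ of $L_f$ such that, in adapted bases, every monomial $\ell\ell'\otimes x$ of $m_f$ satisfies
$$b(\ell)+b(\ell')+a(x)\ge1.$$
This condition does not depend on the adapted bases. It is closed, it is preserved under taking midpoints of pairs $(a,b)$, and it holds for $b=1$. Hence $\psi_f$ is convex and $0\le\psi_f\le\tau/\eta$.

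Put $\Psi_0:=0$ and $\Psi_i:=\psi_{f_1}+\dots+\psi_{f_i}$. Choose $a^{(i)}$ as in Lemma 2.2, depending only on $f_1,\dots,f_i$. The further generators of $J(f_1,\dots,f_{i-1})$ are those of $S_1^{a^{(i-1)}\ge1/8}$, a space of dimension $O_\eta(MR)$.

Let the sequence be balanced and satisfy (1). For $y\in(L+E)^\perp\otimes\bar k$, the derivative of $g_i$ in the direction $y$ is the contraction $m_i(y)$, a quadratic form on $L_i^*\otimes\bar k$. The derivative of $g$ in this direction lies in $(E)$. So the orthogonal sum of the $(-1)^im_i(y)$ vanishes on $Y\otimes\bar k$, whence
$$\sum_i\operatorname{rank}m_i(y)\le2D'.$$
A general $y$ maximizes all these ranks at once. By Lemma 1.5 there are $N_i'\subseteq L_i$ with $\sum\dim N_i'\le2D'$ and
$$m_i\in(N_i'\cdot L_i)\otimes S_1+\operatorname{Sym}^2L_i\otimes(L+E).$$
Let $a$ be $1$ on $L+E$ and $0$ on a complement. Then $\psi_{f_i}(a)\le\eta^{-1}\dim N_i'$, and (4) gives
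$$\Phi_M(a)\le2\dim(L+E)+2D'/\eta\le B'MR,\qquad B':=24B_2+18.$$

Apply Lemma 2.2(b) with $t=B'R$. For each index $i$ it provides, some weighting $b$ with $|b|\le2B'\eta R$ satisfies the condition above for $m_i$ and $a^{(i)}$. In every monomial of $m_i$, one of the three factors has weight at least $1/4$. With $N':=L_i^{b\ge1/4}$, it follows that
$$g_i\in(N')+J(f_1,\dots,f_{i-1})+(L_i+L^+)^3.$$
Here $\dim N'\le8B'\eta R$ and $\dim L^+\le256B'R$. So $i$ is a hit if we take $B_3:=B_2+256B'$.

**4.10. The case $e=3$.** No further generators are needed. Each $g_i$ is a cubic form on $L_i^*$. For a balanced sequence satisfying (1), the direct sum of the $(-1)^ig_i$ vanishes identically on $Y$. By 1.6(b), $\sum\operatorname{ark}g_i\le3D'$. For at least half of the indices, $\operatorname{ark}g_i\le6D'/M$, and then 1.6(a) gives $g_i\in Z+(N')$ with $\dim N'\le54D'/M$. By (4), these indices are hits if we take $B_4:=B_3+54(6B_3+5)$. This proves Proposition 4.5. $\square$

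**4.11. Proof of Theorem 4.1.** Fix $\eta:=1/(2B_4)$ and take $A\ge2c_0$. By 1.2 we may assume $c\le R\le n$. Let $W'\subseteq W$ be a subspace, $\mathcal W'\subseteq W'$ a non-empty set of cubics with $h_Q\le R$, and $M\ge1/\eta$ even.

The elements of $\mathcal W'$ have type $(1;0,R)$ modulo $(Q)$. Apply Proposition 4.5 repeatedly. Alternative (i) can occur at most $B_e/\eta$ times in succession, since $\tau$ cannot become negative. So after $O(1)$ applications the surviving elements have type $(1;0,(1-\eta)R)$, and the cost has grown by $O(MR)$.

Repeat with $(1-\eta)R$ in place of $R$, and continue until this parameter drops below $1$. There are $O(\log n)$ rounds, and their costs are bounded by a geometric series. We obtain an envelope $J$ of cost $O(MR)$ such that $W'':=W'\cap(J+Z)$ contains a proportion at least $(2|W'|^{1/M})^{-O(\log n)}$ of $\mathcal W'$.

Let $w:=\dim W''$. Each vector of a basis of $W''$ lies in $J+(\ell)$ for some linear form $\ell$. By Lemma 4.3(b) and the stability of $W$,
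$$cw\le2\operatorname{cost}J+w,$$
so $w=O(MR/c)$. Lemma 2.4 now applies with $t=R/c$ and an absolute $B$. Take $A\ge7000B^2$. $\square$

# Part 2. Zeros of stable systems

## 5. Non-singular zeros over the residue field

We keep the notation of Part 1. Fix $A\ge10^4$ valid in both Theorems 3.1 and 4.1, and put
$$c_1:=\lceil A\log^2n\rceil,\qquad c_2:=12000\,c_1.$$

**5.1. Theorem.** *Let $Q$ be a $c_2$-stable space of pure quadrics, let $W\subseteq S_3$ be $c_1$-stable over $Q$, and let $0\ne\ell_0\in S_1$. Then $Q$ and $W$ have a common zero $y=(x,u)$ over $k$ with $\ell_0(x)=1$, at which the differentials of a basis of $Q\oplus W$ are linearly independent.*

We shall count zeros with and without a tangent vector and compare the results.

**5.2. Exponential sums.** Fix a non-trivial additive character $\chi$ of $k$. Let $y'=(x',u')$ be a second set of variables. For $P\in S$, let $\partial P(y,y')$ be the derivative of $P$ at $y$ in the direction $y'$. For pure quadrics $g,\tilde g$, cubics $f,\tilde f$ and $\lambda\in S_1$, put
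$$\mathcal E(g,\tilde g,f,\tilde f,\lambda):=\mathbb E_{y,y'}\,\chi\big(g+f+\partial\tilde g+\partial\tilde f+\lambda\big),$$
where $\mathbb E$ denotes the average over $k$-points. Let $(\tilde Q,\tilde W)$ be either $(Q,W)$ or $(0,0)$. For $f\in W$ and $\tilde f\in\tilde W$, put
$$\Theta(f,\tilde f,\lambda):=\sum_{g\in Q,\ \tilde g\in\tilde Q}\mathcal E(g,\tilde g,f,\tilde f,\lambda).$$
The summation confines $(y,y')$ to the common zeros of $Q$ and $\partial\tilde Q$. Hence $\Theta$ is unchanged if we alter $f$ by a cubic in $(Q)$, or $\tilde f$ by a cubic in $(\tilde Q)$.

**5.3. Lemma.** *With $h:=\max\{h_0(f),h_0(\tilde f)\}$, we have $|\mathcal E|\le q^{-(h-1)/37}$.*

*Proof.* Assume $\mathcal E\ne0$ and write $|\mathcal E|=q^{-t}$. Write $f=f_0+\sum u_j\ell_j$ and $\tilde f=\tilde f_0+\sum u_j\tilde\ell_j$ with $f_0,\tilde f_0$ pure. Averaging over $u'$ and $u$ imposes $\tilde\ell_j(x)=0$ and $\ell_j(x)+\tilde\ell_j(x')=0$ for all $j$. So the $\ell_j$ span a space of dimension at most $t$, and so do the $\tilde\ell_j$.

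Next fix $u,u'$ and apply Weyl differencing twice in $x$, with increments $a,b$. The phase becomes $T_{f_0}(a,b,x)+T_{\tilde f_0}(a,b,x')$, up to a term independent of $x$ and $x'$. Hence $\operatorname{ark}f_0$ and $\operatorname{ark}\tilde f_0$ are at most $4t$. By 1.6(a), $h\le t+36t+1$. $\square$

**5.4. Proposition.** *If $(f,\tilde f)\in W\times\tilde W$ is non-zero and $\rho:=\max\{h_Q(f),h_Q(\tilde f)\}$, then $|\Theta(f,\tilde f,\lambda)|\le q^{-\rho/60}$.*

*Proof.* We have $\rho\ge c_1\ge10^4$. Altering $f$ and $\tilde f$ as in 5.2, we may write their pure parts as
$$f_0=\sum_j\mu_jg_j,\qquad\tilde f_0=\sum_j\mu_j\tilde g_j.$$
Here $(\mu_j)$ is a basis of a space $L\subseteq S_1$ with $\dim L\le2\rho$, and the $g_j,\tilde g_j$ are pure quadrics. If $\tilde W=0$, we take all $\tilde g_j=0$. Let $Q^+$ be spanned by $Q$ and these at most $4\rho$ quadrics.

Choose $L^+\supseteq L$ maximizing $c_1\dim(Q^+\cap(L^+))-\dim L^+$, and denote reduction modulo $(L^+)$ by a bar. By maximality, $\overline{Q^+}$ is $c_1$-stable. Comparison with $L$ gives
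$$\dim L^+\le2\rho+c_1\big(4\rho+(\dim L^+)/c_2\big),$$
so $\dim L^+\le12c_1\rho$. Therefore
$$\kappa:=\dim\big(Q\cap(L^+)\big)\le\rho/1000.$$
Choose $Q'\subseteq Q^+$ mapping isomorphically onto a complement of $\bar Q$ in $\overline{Q^+}$. Altering the $g_j,\tilde g_j$ by elements of $Q$, we may assume that they lie in $Q'+(L^+)$.

Let $\mathcal S$ be the set of $g\in Q$ such that $\bar g+\bar\gamma$ has rank at most $\rho$ for some $\gamma\in Q'$. The form $\bar g+\bar\gamma$ determines $\bar g$, so Theorem 3.1 gives $|\mathcal S|\le q^{\kappa+\rho/1000}\le q^{\rho/500}$. Our alterations have not changed $h_Q$, and $h_0\ge h_Q$. By Lemma 5.3, the pairs $(g,\tilde g)\in\mathcal S^2$ therefore contribute at most
$$q^{\rho/250-(\rho-1)/37}\le q^{-\rho/50}$$
to $|\Theta|$.

For the other pairs, fix $u,u'$ and confine $x$ and $x'$ to cosets of $(L^+)^\perp$. All $\mu_j(x)$ and $\mu_j(x')$ are now constant. The phase has degree at most two, with quadratic part
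$$(\bar g+\bar\gamma)(x)+\partial(\bar{\tilde g}+\bar{\tilde\gamma})(x,x'),$$
where $\gamma,\tilde\gamma\in Q'$ depend only on the cosets. Let $r_1,r_2$ be the ranks of $\bar g+\bar\gamma$ and $\bar{\tilde g}+\bar{\tilde\gamma}$. The displayed quadratic form has rank at least $\max\{r_1,r_2\}$. So the average over the cosets has absolute value at most $q^{-(r_1+r_2)/4}$, and one of $r_1,r_2$ exceeds $\rho$.

For $t\geq 0$, put
$$\Sigma(t):=\sum_{j\ge t}q^{j/1000-j/4}\le5q^{-0.249\,t}.$$
By Theorem 3.1, these pairs contribute at most $2q^{2\kappa}\Sigma(0)\Sigma(\rho)\le50q^{-\rho/5}$ for each choice of $u,u'$ and cosets, hence also on average. Finally, $q^{-\rho/50}+50q^{-\rho/5}\le q^{-\rho/60}$. $\square$

**5.5. Proof of Theorem 5.1.** By Theorem 4.1 and Proposition 5.4,
$$\sum_{(f,\tilde f)\ne0}|\Theta(f,\tilde f,\lambda)|\le\sum_{\rho\ge c_1}q^{\rho/500-\rho/60}<\frac1{8q}.$$
In $\Theta(0,0,\lambda)$, the term $g=\tilde g=0$ is $1$ if $\lambda=0$ and is $0$ otherwise. Non-zero elements of $Q$ have rank at least $c_2$. By the Gauss sum estimate just used, the remaining terms total at most $2\Sigma(0)\Sigma(c_2)<1/(8q)$ in absolute value.

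Put $N:=\dim Q+\dim W$. Let $P_0$ be the probability that a random $y$ is a common zero of $Q$ and $W$ with $\ell_0(x)=1$. Let $P_1$ be the probability that, in addition, a random $y'$ lies in the kernel of the Jacobian at $y$. Sum $\chi(-t)\Theta(f,\tilde f,t\ell_0)$ over $t\in k$ and all $f,\tilde f$. The two choices of $(\tilde Q,\tilde W)$ give
$$|q^{N+1}P_0-1|\le\tfrac14,\qquad|q^{2N+1}P_1-1|\le\tfrac14.$$
If the Jacobian had rank less than $N$ at all these zeros, then $P_1\ge q^{1-N}P_0$. This would give $5/4\ge3q/4$, which is false. $\square$

## 6. Models with auxiliary quadrics

Let $K$ be a finite extension of $\mathbb Q_p$ with $p$ odd. We write $\mathfrak o$ for its valuation ring, $\pi$ for a uniformizer, $v$ for the normalized valuation and $k$ for the residue field.

**6.1. Theorem.** *There is an absolute constant $C$ such that any $r$ cubic forms over $K$ in more than $Cr(\log2r)^4$ variables have a common non-trivial zero over $K$.*

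Fix cubic forms $F_1,\dots,F_r\in\mathfrak o[X_1,\dots,X_n]$ with $n\geq2$, and an integer $\nu\ge1$. Let $c_1,c_2$ be as in Section 5.

**6.2. Models.** A *model* consists of the following data:

- variables $x_1,\dots,x_n$ of degree $1$, $u_1,\dots,u_m$ of degree $2$, and $z_1,\dots,z_s$ of degree $3$;
- homogeneous polynomials $G_1,\dots,G_m$ of degree $2$ and $H_1,\dots,H_s$ of degree $3$ in these variables, with coefficients in $\mathfrak o$;
- an $n\times n$ matrix $\Gamma$ over $\mathfrak o$.

The matrices $\partial G/\partial u$ and $\partial H/\partial z$ are square and constant. We require that they and $\Gamma$ have non-zero determinant. We also require that every solution of $G=H=0$ over $\mathfrak o$ satisfy
$$F_1(\Gamma x)\equiv\dots\equiv F_r(\Gamma x)\equiv0\pmod{\pi^\nu}.$$
The *height* of the model is the non-negative integer
$$v(\det\Gamma)+c_2\,v(\det\partial G/\partial u)+c_1c_2\,v(\det\partial H/\partial z).$$

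Taking $m=0$, $s=r$, $H_i=F_i-\pi^\nu z_i$ and $\Gamma=1$ gives a model of height $c_1c_2r\nu$. A model is *minimal* if it has least height and, subject to this, least $m+s$.

Linear changes invertible over $\mathfrak o$, among the $G_j$, among the $H_i$, or within one set of variables, preserve the height. So does adding to $H_i$ a combination of the $G_j$ with coefficients linear in $x$.

**6.3. Proposition.** *In a minimal model, the reductions $\bar G_j$ modulo $\pi$ are pure quadrics and form a basis of a $c_2$-stable space $Q$. The reductions $\bar H_i$ do not involve $z$ and form a basis of a space that is $c_1$-stable over $Q$.*

*Proof.* Suppose $\partial G/\partial u$ has a unit entry. After linear changes, $G_m=u_m-g(x)$ and the other $G_j$ do not involve $u_m$. Substitute $g(x)$ for $u_m$ in the $H_i$, and drop $G_m$ and $u_m$. This gives a model of the same height with smaller $m$, a contradiction. A unit entry of $\partial H/\partial z$ is excluded in the same way.

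Suppose the assertion about the $\bar G_j$ fails. After linear changes,
$$\bar G_1,\dots,\bar G_j\in(x_1,\dots,x_l)\qquad\text{with }l<c_2j.$$
The case $l=0$ covers linear dependence. Replace $x_1,\dots,x_l$ by $\pi x_1,\dots,\pi x_l$, adjust $\Gamma$ accordingly, and divide $G_1,\dots,G_j$ by $\pi$. This gives a model whose height has changed by $l-c_2j<0$, again a contradiction.

Suppose the assertion about the $\bar H_i$ fails. After the changes allowed in 6.2, there are quadrics $g_1,\dots,g_e\in\mathfrak o[x,u]$ and integers $l,j$ with $l+e<c_1j$ such that
$$H_i\equiv\sum_{b=1}^e\ell_{ib}\,g_b\pmod{(\pi,x_1,\dots,x_l)}\qquad(1\le i\le j),$$
where the $\ell_{ib}$ are linear in $x$. Adjoin variables $u_1',\dots,u_e'$ of degree $2$ and the equations $g_b-\pi u_b'=0$. This multiplies $\det\partial G/\partial u$ by $(-\pi)^e$. For $i\le j$, replace $H_i$ by
$$H_i-\sum_b\ell_{ib}\,(g_b-\pi u_b'),$$
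which lies in $(\pi,x_1,\dots,x_l)$. Now scale $x_1,\dots,x_l$ by $\pi$ as before and divide $H_1,\dots,H_j$ by $\pi$. An integral solution of the new equations yields one of the old equations, so we again have a model. Its height has changed by
$$l+c_2e-c_1c_2j\le c_2(l+e-c_1j)<0,$$
a final contradiction. $\square$

**6.4. Proof of Theorem 6.1.** Setting superfluous variables equal to zero, we may assume $n=\lceil Cr(\log2r)^4\rceil$. Then $\log n\le(\log2C+5)\log2r$, while $c_1c_2=O(\log^4n)$. For a sufficiently large absolute constant $C$, we therefore have
$$n\ge4c_1c_2r.$$

Take a minimal model. After a change of the variables $x$, we have $\Gamma=U\operatorname{diag}(\pi^{a_1},\dots,\pi^{a_n})$ with $U\in\mathrm{GL}_n(\mathfrak o)$ and $0\le a_1\le\dots\le a_n$. Since $\sum a_i$ is at most the height,
$$a_1\le c_1c_2r\nu/n\le\nu/4.$$

By Proposition 6.3 and Theorem 5.1, the reduced equations have a zero $(\bar x,\bar u)$ with $\bar x_1=1$ at which their Jacobian has rank $m+s$. Put $z=0$ and lift this zero by Hensel's lemma to a solution over $\mathfrak o$. Its coordinate $x_1$ is a unit, so $X:=\pi^{-a_1}\Gamma x$ is a primitive vector of $\mathfrak o^n$. Moreover,
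$$v\big(F_i(X)\big)\ge\nu-3a_1\ge\nu/4\qquad(1\le i\le r).$$
Such a vector exists for every $\nu$. The primitive vectors form a compact set, so one of them is a common zero of $F_1,\dots,F_r$. $\square$

**6.5. Corollary.** *If $K$ has odd residue characteristic, then $\log V_K(r)/\log r\to1$ as $r\to\infty$, uniformly in $K$.*

*Proof.* Let $\mathrm N$ be the norm form of the unramified cubic extension of $K$. The form $\mathrm N(\mathbf x)+\pi\mathrm N(\mathbf y)+\pi^2\mathrm N(\mathbf z)$ in nine variables has only the trivial zero. Taking $r$ copies in disjoint variables gives $V_K(r)\ge9r$. Combine this with Theorem 6.1. $\square$

## References

[AH] T. Ananyan and M. Hochster, *Small subalgebras of polynomial rings and Stillman's conjecture*, J. Amer. Math. Soc. **33** (2020), 291–309.

[AK] J. Ax and S. Kochen, *Diophantine problems over local fields I*, Amer. J. Math. **87** (1965), 605–630.

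[BLM] B. J. Birch, D. J. Lewis and T. G. Murphy, *Simultaneous quadratic forms*, Amer. J. Math. **84** (1962), 110–115.

[BLR] S. Bosch, W. Lütkebohmert and M. Raynaud, *Néron Models*, Springer, 1990.

[CM] A. Cohen and G. Moshkovitz, *Structure vs. randomness for bilinear maps*, Discrete Anal. 2022, Paper No. 12.

[De] V. B. Dem'yanov, *On cubic forms in discretely normed fields*, Dokl. Akad. Nauk SSSR **74** (1950), 889–891.

[Der] H. Derksen, *The G-stable rank for tensors and the cap set problem*, Algebra Number Theory **16** (2022), 1071–1097.

[Di] R. Dietmann, *Systems of cubic forms over p-adic fields*, arXiv:2611.39908.

[DW] R. Dietmann and T. D. Wooley, *Systems of cubic forms: semistability, minimal models and local solubility*, arXiv:2612.43720.

[Fl] H. Flanders, *On spaces of linear transformations with bounded rank*, J. London Math. Soc. **37** (1962), 10–16.

[HB] D. R. Heath-Brown, *Zeros of systems of $\mathfrak p$-adic quadratic forms*, Compos. Math. **146** (2010), 271–287.

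[Ke] G. R. Kempf, *Instability in invariant theory*, Ann. of Math. **108** (1978), 299–316.

[KPS] S. Khanna, A. Putterman and M. Sudan, *Code sparsification and its applications*, Proc. ACM–SIAM Symposium on Discrete Algorithms, 2024.

[Le] D. J. Lewis, *Cubic homogeneous polynomials over p-adic number fields*, Ann. of Math. **56** (1952), 473–478.

[Lo] S. Lovett, *The analytic rank of tensors and its applications*, Discrete Anal. 2019, Paper No. 7.

[Sc] W. M. Schmidt, *On cubic polynomials III. Systems of p-adic equations*, Monatsh. Math. **93** (1982), 211–223.

[SS] S. Shalev-Shwartz, *Online learning and online convex optimization*, Found. Trends Mach. Learn. **4** (2012), 107–194.
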